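\documentclass[12pt]{amsart}
\usepackage{fullpage,url}
\usepackage{amssymb}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{%
 {\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\bg}{{\mathbf g}}

\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
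\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}[theorem]{Algorithm}

\begin{document}

\title{Twists of rank two and the Hasse principle for Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Kummer varieties attached to $2$-coverings of the Jacobian of a hyperelliptic curve over $\Q$ whose Weierstrass points are rational. Assuming the finiteness of Tate-Shafarevich groups and an irreducibility condition on the $4$-torsion, we prove that the Brauer-Manin obstruction is the only obstruction to the Hasse principle. Earlier theorems of this kind produce a quadratic twist of rank one, and so need a hypothesis guaranteeing odd parity. We need none: when the parity is even, we construct a twist of rank two on which the given covering has a rational point.
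\end{abstract}

\maketitle

\section{Introduction}

Let $f(x)=(x-a_1)\cdots(x-a_n)$, where $n=2g+1\ge 5$ and the $a_i$ are distinct integers. For $d\in\Q^*$ let $J_d$ be the Jacobian of $dy^2=f(x)$, and put $J=J_1$. All the $J_d$ have the same $2$-torsion module $V$, so the middle terms of the sequences
\begin{equation}\label{exact}
0\to J_d(\Q)/2J_d(\Q)\to \Sel^{(2)}(J_d)\to\Sha(J_d)[2]\to 0
\end{equation}
all lie in $H^1(\Q,V)$. A class $\delta\in H^1(\Q,V)$ defines a $2$-covering $Y_d$ of each $J_d$, with an involution $\iota$ lifting $-1$. The desingularized quotient $X$ of $Y_d$ by $\iota$ does not depend on $d$. It is the {\em Kummer variety} of $\delta$, and for $g=2$ it is a K3 surface.

Logan and van Luijk \cite{LvL} and Corn \cite{Corn} used Brauer-Manin obstructions on such surfaces to show that $\delta$ does not come from the left side of (\ref{exact}). This paper concerns the converse. If there is no obstruction, must $X$ have a rational point? The question is noted in \cite{Corn}, and Skorobogatov \cite{Sko} has conjectured that the answer is yes for every K3 surface.

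For Kummer varieties, cases have been proved by Skorobogatov and Swinnerton-Dyer \cite{SSD}, Harpaz and Skorobogatov \cite{HS}, Harpaz \cite{Har}, Morgan \cite{Mor2}, and Bartel and Morgan \cite{BM1,BM2}. These results assume that $\Sha$ is finite; see \cite{CTS} for the removal of this assumption for products of elliptic curves over $\Q$. Each proof finds a twist of Selmer rank one (on each factor, over the endomorphism ring), and each theorem has a hypothesis ensuring that twists of odd rank are available. But the local solubility of $Y_d$ can force the Selmer rank of $J_d$ to be even. One must then find a twist of rank at least two, which descent and parity alone do not provide.

We treat both parities. Let $G=\Gal(\Qbar/\Q)$, and write $G_K$ for the subgroup fixing a number field $K$. As $G$ acts trivially on $V$, the class $\delta$ is a homomorphism $G\to V$; let $\Q(\delta)$ be the field it cuts out. The action on $J[4]$ is recorded by the homomorphism
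\[
\gamma\colon G\to\End(V),\qquad \gamma(\sigma)(2P)=\sigma P-P\quad (P\in J[4]).
\]
Our one hypothesis on $f$ and $\delta$ is:
\begin{equation}\tag{I}
\Gamma:=\gamma\bigl(G_{\Q(\delta,\sqrt{-1})}\bigr)\text{ generates the $\F_2$-algebra }\End(V).
\end{equation}
It holds, for example, if the $\sqrt{a_i-a_j}$, $i<j$, generate independent quadratic extensions of $\Q(\delta,\sqrt{-1})$. We may suppose that $\delta\neq0$, since otherwise $X$ has obvious rational points.

\begin{theorem}\label{main}
Suppose that $\delta\ne0$ satisfies {\rm (I)} and that $X({\mathbb A}_\Q)^{\Br_1}\neq\emptyset$. Then there is a $d\in\Q^*$ such that $J_d$ has $2^\infty$-Selmer rank $1$ or $2$, and the class of $Y_d$ lies in the maximal divisible subgroup of $\Sha(J_d)$. If $\Sha(J_d)[2^\infty]$ is finite, then $X(\Q)$ is Zariski dense in $X$.
\end{theorem}

The closest results are those of Harpaz and of Bartel and Morgan, which also concern rational $2$-torsion. Harpaz allows a Brauer-Manin obstruction, but requires a system of primes of multiplicative reduction of a special kind. Bartel and Morgan assume the analogue of (I) with $\Q(\delta)$ in place of $\Q(\delta,\sqrt{-1})$. They also assume that $\delta$ is the only nonzero Selmer class split by $\Q(\delta)$, and that the parity is odd. For hyperelliptic Jacobians satisfying (I), Theorem \ref{main} replaces these last two assumptions by the necessary Brauer-Manin condition. We do not prove the finiteness of $\Sha$, and our method needs $f$ to split.

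In the even case one of the two generators is put on the curve by hand: we take $d=t\prod(s-a_it)$. The other is supplied by parity, and two descents show that it is $\delta$. Controlling a $2$-descent in such a family by additive combinatorics is an idea of Koymans and Pagano \cite{KP}; see also \cite{Zyw}, and \cite{HSW} for the same input in the fibration method. Our second descent needs more, because the prime values of the forms $t$ and $s-a_it$ must split in a nonabelian field. We deduce the required statement from a theorem of Kai \cite{Kai}.

\section{The Brauer-Manin obstruction}

\subsection{Generalities}
We write $\Br_1X$ for the kernel of $\Br X\to\Br X_{\Qbar}$, and $X({\mathbb A}_\Q)^{\Br_1}$ for the set of adelic points $(x_v)$ with $\sum_v\inv_v\calA(x_v)=0$ for all $\calA\in\Br_1X$. We identify $\mu_2$ and $\frac12\Z/\Z$ with $\F_2$. For $c\in\Q^*$ let $[c]\colon G\to\F_2$ be the character of $\Q(\sqrt c)$. Let $e\colon V\times V\to\F_2$ be the Weil pairing. The invariance of the Weil pairing on $J[4]$ shows that the elements of $\Gamma$ are self-adjoint for $e$. The classes $w_i$ of the divisors $(a_i,0)-\infty$ generate $V$, with the single relation $\sum w_i=0$, and $e(w_i,w_j)=1$ for $i\ne j$.

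The {\em bad} places are $\infty$, $2$ and the primes dividing some $a_i-a_j$, $i\neq j$. Let $\calK_v(d)\subset H^1(\Q_v,V)$ be the image of $J_d(\Q_v)$. It is its own annihilator under local duality, and $Y_d(\Q_v)\neq\emptyset$ exactly when it contains the restriction of $\delta$. We use four standard facts.

\smallskip
{\bf Fact 1.} The image in $H^1(\Q,V)$ of the point $w\in V\subset J_d(\Q)$ is $\kappa_d(w)=\gamma(\cdot)w+[d]w$.

\smallskip
{\bf Fact 2.} Let $q$ be a good prime. If $\ord_q d$ is even, $\calK_q(d)$ consists of the unramified classes. If $\ord_q d$ is odd, let $\tau_q$ generate tame inertia and let $\varphi_q$ be a Frobenius element fixing $\sqrt d$. Then $\calK_q(d)$ is the restriction of $\kappa_d(V)$, so it is defined by
\[
b(\varphi_q)=\gamma(\varphi_q)\,b(\tau_q).
\]

{\bf Fact 3.} Put $L_0=t$ and $L_i=s-a_it$ for $1\le i\le n$. If $d=\prod_{i=0}^nL_i(s,t)\ne0$, then $dy^2=f(x)$ has a rational point with $x=s/t$. Its image in $\Sel^{(2)}(J_d)$ is $\sum_{i=1}^n[L_i(s,t)]w_i$, because its pairing with $w_j$ is $[d(x-a_j)]$.

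\smallskip
{\bf Fact 4.} The parity of $\dim\Sel^{(2)}(J_d)$ depends only on the square classes of $d$ at the bad places. Indeed, by \cite[Theorem 10.12]{Mor1} the change in parity is the sum of the dimensions of the cokernels of the local norm maps, and at a good prime this dimension is $0$ or $2g$.

\subsection{The key formula}
Let $\langle\ ,\ \rangle_d$ be the Cassels-Tate pairing on $\Sel^{(2)}(J_d)$. It is alternating, since the curve has a rational point. We recall its description in \cite[\S12.2]{PS}, keeping track of $d$. Cup products of $V$-valued cochains are taken using $e$, and $\partial$ is the coboundary.

Let $a,b\in\Sel^{(2)}(J_d)$. Choose a cochain $\tilde a\colon G\to J[4]$ with $2\tilde a=a$. For the action of $G$ on $J_d[4]$, its coboundary is $\partial\tilde a+[d]\cup a$. Since $H^3(\Q,\Qbar^*)=0$, there is a $2$-cochain $\epsilon$ with values in $\Qbar^*$ such that $\partial\epsilon=\partial\tilde a\cup b$. Since $a\cup b$ is locally trivial, there is a cochain $\eta=\eta_{a,b}\colon G\to\F_2$ with $\partial\eta=a\cup b$. For each $v$ let $a_v$ be a cocycle with values in $J_d[4]$ which lifts $a$ and comes from $J_d(\Q_v)$. Then
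\begin{equation}\label{CT}
\langle a,b\rangle_d=\sum_v\inv_v\bigl((\tilde a-a_v)\cup b-\epsilon-[d]\cup\eta\bigr).
\end{equation}
The equation $\partial\eta=a\cup b$ shows that $\eta$ is a conjugation-invariant homomorphism on $\ker a\cap\ker b$, and that
\begin{equation}\label{square}
\eta(\sigma^2)=e(a(\sigma),b(\sigma))\qquad(\sigma\in G).
\end{equation}
Versions of the next lemma appear in \cite{Smi}, \cite{Har} and \cite{Mor2}.

\begin{lemma}\label{vary}
Let $a,b\in\Sel^{(2)}(J_d)\cap\Sel^{(2)}(J_{d'})$. Let $T$ be a set of places containing the bad ones. Suppose that $a$, $b$ and $\eta$ factor through an extension unramified outside $T$, and that $d/d'$ is a square at each place of $T$. Then
\[
\langle a,b\rangle_d-\langle a,b\rangle_{d'}=\sum_{q\notin T}\ord_q(dd')\,\eta(\varphi_q).
\]
\end{lemma}

{\em Proof:} Use the same $\tilde a$, $\epsilon$ and $\eta$ in (\ref{CT}) for $d$ and $d'$. The terms at $T$ agree. At $q\notin T$ they differ by the invariant of $(a_q-a_q')\cup b+[dd']\cup\eta$. If $d$ and $d'$ both have even valuation, this cocycle is unramified and has invariant $0$. Otherwise $a$ and $b$ are trivial at $q$ by Fact 2, and $\eta$ restricts to an unramified character. $\Box$

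\subsection{Elements of $\Br_1X$}
Some of these pairings are Brauer-Manin pairings on $X$; compare \cite{Har}. Let $U\subset X$ be the complement of the exceptional divisors. Then $U=Y_d^\circ/\iota$ for every $d$, where $Y_d^\circ$ is the complement of the fixed points of $\iota$.

\begin{lemma}\label{brauer}
Let $b\colon\Gal(\Q(\delta)/\Q)\to V$ be a homomorphism such that $e(\delta(\sigma),b(\sigma))=0$ for all $\sigma$. There is a class $\calA_b\in\Br_1X$ with the following property. If $\delta,b\in\Sel^{(2)}(J_d)$, and each $x_v$ is the image of a point of $Y_d^\circ(\Q_v)$, then
\[
\langle\delta,b\rangle_d=\sum_v\inv_v\calA_b(x_v).
\]
\end{lemma}

{\em Proof:} The group $H^2(\Gal(\Q(\delta)/\Q),\F_2)$ is the space of quadratic forms on $\Gal(\Q(\delta)/\Q)$, and $\delta\cup b$ corresponds to the zero form. So we may take $\eta=\eta_{\delta,b}$ to factor through $\Gal(\Q(\delta)/\Q)$.

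Let $\chi\colon\pi_1(U)\to\F_2$ be the character of $Y_1^\circ\to U$. The covering map $Y_1\to J$ gives a section over $U$ of the twist of $J$ by $\chi$, and the torsor of halves of this section is $\delta$. Hence its Kummer class modulo $4$ is represented by a cocycle $c\colon\pi_1(U)\to J[4]$, for the twisted action, with $2c=\delta$. The cochain
\[
(\tilde\delta-c)\cup b-\epsilon-\chi\cup\eta
\]
is a $2$-cocycle on $\pi_1(U)$, and so defines $\calA_b\in\Br U$. Over $\Q(\delta)$ the cochains $b$ and $\eta$ vanish and $\calA_b$ becomes constant. Each exceptional divisor has field of constants $\Q(\delta)$, so $\calA_b$ has no residues and lies in $\Br_1X$. At $x_v$ the character $\chi$ specializes to $[d]$, and $c$ specializes to an admissible $\delta_v$. Now compare with (\ref{CT}). $\Box$

\begin{algorithm}\label{alg}
We find the twist in Theorem \ref{main} as follows.
\begin{enumerate}
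\item Find a twist $d_*$ and a subspace $\Sigma\subset\Sel^{(2)}(J_{d_*})$ on which the Cassels-Tate pairing has radical $\{0,\delta\}$.
\item If the parity is even, pass to a twist of the form $\prod L_i(s,t)$, retaining $\Sigma$.
\item Multiply by further primes, so as to remove every Selmer class not accounted for by $\Sigma$, the torsion, or the point of Step (2).
\item In the even case, Step (3) destroys the point. Restore it by choosing a new pair $(s,t)$ with $t$ divisible by the new primes.
\end{enumerate}
\end{algorithm}

{\em Comments on the algorithm:} The Brauer-Manin hypothesis is used only in Step (1). Step (4) introduces $n+1$ large primes, which must disturb neither the Selmer group nor the pairing on $\Sigma$. The first requirement concerns Legendre symbols. By Lemma \ref{vary}, the second concerns Frobenius elements in a field that is usually nonabelian.

\section{Selmer groups of partial twists}

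\subsection{Adding primes}
\begin{definition}
A {\em partial twist} is a family $\dd=(d_v)_{v\in T}$, where $T$ is a finite set of places containing the bad ones and $d_v\in\Q_v^*$. Its Selmer group $\Sel(\dd)$ consists of the classes in $H^1(\Q,V)$ which are unramified outside $T$ and lie in $\calK_v(d_v)$ for all $v\in T$.
\end{definition}

\begin{lemma}\label{complete}
Suppose that $d/d_v$ is a square for all $v\in T$, and that $d$ has odd valuation at exactly one prime $p\notin T$. Then $\Sel^{(2)}(J_d)=\kappa_d(V)\oplus\Sel(\dd)$.
\end{lemma}

{\em Proof:} We have $\kappa_d(w)(\tau_p)=w$. So each Selmer class is uniquely the sum of an element of $\kappa_d(V)$ and a Selmer class unramified at $p$, and the latter lies in $\Sel(\dd)$. Conversely, let $b\in\Sel(\dd)$. Reciprocity for $b\cup\kappa_d(w)$ gives $e(w,b(\varphi_p))=0$ for all $w$. Hence $b$ is trivial at $p$, and is a Selmer class. $\Box$

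\smallskip
Such a $d$ always exists, by Dirichlet's theorem.

Let $E_T$ be the largest multiquadratic field unramified outside $T$. For $\sigma\in G_{\Q(\sqrt{-1})}$, all primes with Frobenius $\sigma$ in $E_T$ have the same image $\nu(\sigma)$ in $\bigoplus_{v\in T}\Q_v^*/\Q_v^{*2}$. The map $\nu$ is a homomorphism. For $b\in H^1(\Q,V)$ unramified outside $T$, the sum over $T$ of the local pairings of $b$ with $\nu(\sigma)\otimes x$ is $e(x,b(\sigma))$. All this follows from quadratic reciprocity.

Suppose we are given elements $\sigma_j\in G_{\Q(\sqrt{-1})}$ and a symmetric matrix $\Lambda$ over $\F_2$. By Chebotarev's theorem we can successively choose primes $q_j\notin T$, having Frobenius $\sigma_j$ in any given finite Galois extension containing $E_T$, and then uniformizers $d_{q_j}$, so that $[q_k](\varphi_{q_j})=\Lambda_{jk}$ for all $j,k$. The diagonal entries are arranged by the choice of uniformizers. We say that $q_j$ and $q_k$ are {\em linked} if $\Lambda_{jk}=1$; entries that we do not mention are $0$.

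By Fact 2, the Selmer group of the enlarged partial twist consists of the classes $b+\sum_j[q_j]x_j$, with $b$ unramified outside $T$ and $x_j\in V$, such that
\begin{align}
(b_v)_{v\in T}+\sum_j\nu(\sigma_j)\otimes x_j&\in\bigoplus_{v\in T}\calK_v(d_v),\label{old}\\
b(\sigma_j)+\sum_k\Lambda_{jk}x_k&=\gamma(\sigma_j)x_j\quad\text{for all }j.\label{new}
\end{align}
Here $b_v$ is the restriction of $b$ at $v$. We also write $x(q_j)$ for $x_j$.

\subsection{Shrinking the Selmer group}
The next proposition is close to a consequence of the distribution theorem of \cite{BM1}. We give a direct proof.

\begin{proposition}\label{shrink}
Let $\dd$ be a partial twist on $T$. Let $F$ be a subfield of $E_T$ containing $\sqrt{-1}$, such that $\gamma(G_F)$ generates $\End(V)$. Let $\Sel_F(\dd)$ be the group of classes in $\Sel(\dd)$ that vanish on $G_{F(J[4])}$. Then $\dd$ can be enlarged to a partial twist $\dd'$, by primes $q$ that split in $F$ and uniformizers $d_q$, so that
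\[
\dim\Sel(\dd')\le\dim\Sel_F(\dd)+1.
\]
We may also require the Frobenius elements of the new primes to have product $1$ in a given finite Galois extension unramified outside $T$.
\end{proposition}

{\em Proof:} Enlarging $\dd$ cannot enlarge $\Sel_F(\dd)$. For the first assertion it is therefore enough to lower $\dim\Sel(\dd)$ whenever $\Sel_F(\dd)$ has codimension at least $2$. In that case there are $\alpha,\alpha'\in G_{F(J[4])}$ and $w,w'\in V$ such that
\[
\lambda(b)=e(w,b(\alpha))\quad\text{and}\quad\lambda'(b)=e(w',b(\alpha'))
\]
are independent linear forms on $\Sel(\dd)$.

We first explain how to join two new primes $q,q'$ by an {\em edge} of weight $\theta=\gamma(\sigma)$, where $\sigma\in G_F$. Take primes $r_1,r_2,r_3$ with Frobenius $\sigma$ and primes $r_1',r_2',r_3'$ with Frobenius $1$. Link each $r_j$ to $r_j'$. Link $q$ to $r_1'$ and $r_3'$, and link $q'$ to $r_2'$ and $r_3'$. The equations (\ref{new}) at these six primes say that
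\[
x(r_1)=x(q),\quad x(r_2)=x(q'),\quad x(r_3)=x(q)+x(q'),\quad x(r_j')=b(\sigma)+\theta x(r_j).
\]
So the six primes contribute nothing to (\ref{old}). They contribute $\theta x(q')$ to the equation at $q$, and $\theta x(q)$ to the equation at $q'$.

Next let $\Theta=\theta_1\cdots\theta_k$ be a word in $\gamma(G_F)$, with $k\ge0$. Take linked pairs of primes $q_j,q_j'$ for $0\le j\le k$, and join $q_{j-1}'$ to $q_j$ by an edge of weight $\theta_j$. Give $q_0$ the Frobenius $\alpha$, give $q_k'$ the Frobenius $\alpha'$, and give the other members of these pairs the Frobenius $1$. Since $\gamma(\alpha)=\gamma(\alpha')=0$, the equations (\ref{new}) become
\[
x(q_0')=b(\alpha),\quad x(q_j')=\theta_jx(q_{j-1}'),\quad x(q_k)=b(\alpha'),\quad x(q_{j-1})=\theta_jx(q_j).
\]
For each $b$ they have a unique solution. Its contribution to (\ref{old}) is
\[
\nu(\alpha)\otimes\Theta b(\alpha')+\nu(\alpha')\otimes\Theta^\dagger b(\alpha),
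\]
where $\Theta^\dagger=\theta_k\cdots\theta_1$ is the adjoint of $\Theta$. Using disjoint configurations for several words, we obtain the same conclusion for any $\Theta\in\End(V)$.

Take $\Theta(x)=e(w',x)w$. The new Selmer group is then isomorphic to the group of $b$, unramified outside $T$, such that
\[
(b_v)_{v\in T}+\lambda'(b)\,\nu(\alpha)\otimes w+\lambda(b)\,\nu(\alpha')\otimes w'\in\bigoplus_{v\in T}\calK_v(d_v).
\]
Pairing this with any $a\in\Sel(\dd)$ gives $\lambda'(b)\lambda(a)+\lambda(b)\lambda'(a)=0$. Hence $\lambda(b)=\lambda'(b)=0$ and $b\in\Sel(\dd)$. The dimension has dropped by $2$.

For the last assertion, add a prime $q$ with any Frobenius $\sigma\in G_F$, linked to a prime $q'$ with Frobenius $1$. Then (\ref{new}) gives $x(q)=0$ and $x(q')=b(\sigma)$, so the dimension of the Selmer group is unchanged. $\Box$

\section{The second descent for $X$}

Here we carry out Step (1) of Algorithm \ref{alg}. For a finite subspace $\Sigma\subset H^1(\Q,V)$, let $\Q(\Sigma)$ be the field cut out by its elements.

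\begin{proposition}\label{model}
Under the hypotheses of Theorem \ref{main}, there exist:
\begin{itemize}
\item a nonzero integer $d_*$;
\item a finite set $T_0$ containing the bad places, the primes $\le n$ and the primes dividing $d_*$;
\item a subspace $\Sigma\ni\delta$ of $\Sel^{(2)}(J_{d_*})$, of odd dimension and unramified outside $T_0$;
\item a Galois number field $M\supset E_{T_0}$, unramified outside $T_0$;
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(a)] $\gamma(G_{\Q(\Sigma,\sqrt{-1})})=\Gamma$.
\item[(b)] A class that vanishes on $G_{\Q(\Sigma,J[4])}$ and lies in $\calK_v(d_*)$ for all $v\in T_0$ belongs to $\Sigma$.
\item[(c)] Let $d/d_*$ be a square at each place of $T_0$. Suppose that the primes outside $T_0$ at which $d$ has odd valuation split in $\Q(\Sigma)$, and have Frobenius elements with product $1$ in $\Gal(M/\Q)$. Then $\Sigma\subset\Sel^{(2)}(J_d)$, and the restriction of $\langle\ ,\ \rangle_d$ to $\Sigma$ has radical $\{0,\delta\}$.
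\end{enumerate}
\end{proposition}

{\em Proof:} Let $T$ contain the bad places, the primes $\le n$ and the primes at which $\delta$ ramifies. Take it so large that the finitely many classes $\calA_b$ of Lemma \ref{brauer} vanish on $X(\Q_v)$ for $v\notin T$. By hypothesis and continuity there are points $x_v\in U(\Q_v)$, $v\in T$, with $\sum_{v\in T}\inv_v\calA_b(x_v)=0$ for all $b$. Choose $d_v$ so that $x_v$ lifts to $Y_{d_v}(\Q_v)$. This gives a partial twist $\dd$ with $\delta\in\Sel(\dd)$. We enlarge it several times, keeping the names $\dd$ and $T$.

First add one prime for each element of $\Gal(\Q(\delta,J[4])/\Q(\delta))$, with that element as Frobenius and with $d_v$ a uniformizer. By Fact 2, an element of $\Sel(\dd)$ that vanishes on $G_{\Q(\delta,J[4])}$ now vanishes on $G_{\Q(\delta)}$. Let $\Sigma_0$ be the group of these elements. It contains $\delta$.

Next we construct classes $b_1,\dots,b_m$, where $m\ge\dim\Sigma_0$ and $m+\dim\Sigma_0$ is odd. Each $b_j$ comes with a new block of primes. It is trivial at all earlier places, the earlier classes are trivial at its block, and its values on inertia in its block span $V$. These properties make $(b_1,\dots,b_j)$ map $G_{\Q(\delta,J[4])}$ onto $V^j$. In particular every $\theta\in\Gamma$ is $\gamma(\sigma)$ for some $\sigma$ that fixes $\Q(\delta,\sqrt{-1})$ and is killed by the classes constructed so far.

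The block is as follows. For each $x\in V$ take two primes $r_x,r_x'$ with Frobenius $1$. For each $(\theta,x)\in\Gamma\times V$ take two primes $q_{\theta,x},q'_{\theta,x}$ with the same Frobenius $\sigma$, chosen as above, and link both to $r_{\theta x}$. Put
\[
b_j=\sum_x[r_xr_x']\,x+\sum_{\theta,x}[q_{\theta,x}q'_{\theta,x}]\,x.
\]
This class satisfies (\ref{new}) and has the stated properties. Let $\Sigma_1$ be the span of the $b_j$, and put $\Sigma=\Sigma_0\oplus\Sigma_1\subset\Sel(\dd)$. Property (a) is clear.

Suppose that $b\in\Sel(\dd)$ vanishes on $G_{\Q(\Sigma,J[4])}$. Write $b=b_0+\sum\phi_j\circ b_j$, where $\phi_j\in\End(V)$ and $b_0$ vanishes on $G_{\Q(\delta,J[4])}$. The local conditions at the places preceding the blocks give $b_0\in\Sigma_0$. The condition at $q_{\theta,x}$ in the $j$th block then reads $\phi_j\theta x=\theta\phi_jx$. By (I), each $\phi_j$ is a scalar, so $b\in\Sigma$. This will give (b).

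Fix the cochains $\eta_{a,b}$ for $a,b\in\Sigma$. They factor through a finite Galois extension. Add to $T$ the primes ramified in it that are not already there, with $d_v=1$. Let $M_0$ be its compositum with $E_T$. Choose $d$ and $p$ as in Lemma \ref{complete}. Given $\sigma_1,\dots,\sigma_k\in G$, we may replace $p$ by a prime whose Frobenius in $M_0$ is $\varphi_p\sigma_1^2\cdots\sigma_k^2$. This does not change the square classes of $d$ at $T$. By Lemma \ref{vary} and (\ref{square}), it adds $\sum B_{\sigma_j}$ to the pairing on $\Sigma$, where
\[
B_\sigma(a,b)=e(a(\sigma),b(\sigma)).
\]

If $b\in\Sigma_0$ and $B_\sigma(\delta,b)=0$ for all $\sigma$, then $\langle\delta,b\rangle_d=0$ by Lemma \ref{brauer} and the choice of the $x_v$. So the linear form $\langle\delta,\cdot\rangle_d$ on $\Sigma_0$ lies in the span of the $B_\sigma(\delta,\cdot)$. We can therefore make it zero.

The $B_\sigma$ also span every alternating form on $\Sigma$ that vanishes on $\Sigma_0\times\Sigma_0$. To see this, recall that for $\rho\in G_{\Q(\delta)}$ the values $b_j(\rho)$ are arbitrary. The forms $B_\rho$ thus span the alternating forms on $\Sigma/\Sigma_0$. The forms $B_{\sigma\rho}-B_\sigma-B_\rho$ vanish on $\Sigma_0\times\Sigma_0$, and their restrictions $e(a(\sigma),b(\rho))$ to $\Sigma_0\times\Sigma_1$ span all bilinear forms there.

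Now $\Sigma/\langle\delta\rangle$ has even dimension, at least twice that of $\Sigma_0/\langle\delta\rangle$. Any alternating form on the latter extends to a nondegenerate one on the former. So we can choose $p$ to make the radical of the pairing on $\Sigma$ exactly $\{0,\delta\}$. Let $d_*$ be the resulting squarefree twist, and put $T_0=T\cup\{p\}$ and $M=M_0(\sqrt p)$. Property (c) follows from Lemma \ref{vary}. $\Box$

\section{Prime values of linear forms}

For $M=\Q$ the following is a case of the theorem of Green, Tao and Ziegler. For a single linear equation in Chebotarev primes, see \cite{Kane}.

\begin{proposition}\label{primes}
Let $M$ be a Galois number field, and let $L_0,\dots,L_n\in\Z[s,t]$ be pairwise nonproportional primitive linear forms. Let $T$ be a finite set of places containing $\infty$, the primes $\le n$ and the primes ramified in $M$. Let $m_0,\dots,m_n$ be nonzero integers with all prime factors in $T$. Suppose we are given $(s_v,t_v)\in\Z_v^2$, for each finite $v\in T$, at which every $L_i/m_i$ is a unit and a norm from $M\otimes\Q_v$. Suppose also that all $L_i/m_i$ are positive at some real point.

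Then there is a pair $(s,t)\in\Z^2$, arbitrarily close to each $(s_v,t_v)$, such that the numbers $L_i(s,t)/m_i$ are distinct primes outside $T$ that split completely in $M$.
\end{proposition}

\subsection{The results we use}
Below $N\to\infty$, and $w\to\infty$ as slowly as we please. We put $W=W_0\prod_{p\le w}p$, with $W_0$ fixed, and we write $\EE$ for an average. A {\em nilsequence} is a function $F(\bg(\cdot)\Delta)$. Here $\bg$ is a polynomial map to a fixed filtered, connected, simply connected nilpotent Lie group with lattice $\Delta$, and $F$ has bounded Lipschitz norm. Both $F$ and $\bg$ may vary with $N$. A real polynomial is {\em smooth at scale $Y$} if it agrees modulo $1$, at integer points, with one whose coefficients of degree $j\ge1$ are $O(Y^{-j})$.

\smallskip
{\bf (A)} Let $\Phi_0,\dots,\Phi_n$ be functions supported on integers $k\asymp N$. Suppose that $\Phi_i(k)\ll(\varphi(W)/W)\log N$, and that $\Phi_i(k)=0$ unless $Wk+b_i$ is prime, where $0<b_i<W$. Let $h_i$ be bounded functions, also supported on $k\asymp N$, such that $\Phi_i-h_i$ has correlation $o(1)$ with every nilsequence. Let $\psi_i$ be integral affine-linear forms with fixed, pairwise nonproportional linear parts and bounded constant terms. Then the averages of $\prod\Phi_i\circ\psi_i$ and $\prod h_i\circ\psi_i$ over a box of side $\asymp N$ differ by $o(1)$. This is \cite[Propositions 6.4, 7.1 and 10.1]{GT1} together with the inverse theorem \cite{GTZ}. The factor $W_0$ only restricts the majorant of \cite{GT1} to a progression of fixed modulus.

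\smallskip
{\bf (B)} A polynomial orbit $\bg(y)\Delta$ is equidistributed on cubes of side $\asymp Y$ at distance $O(Y)$ from the origin, and on their residue classes of fixed modulus, unless $\xi\circ\bg$ is smooth at scale $Y$ along a subsequence for some fixed nontrivial horizontal character $\xi$. In one variable, after passing to a subsequence, we can write $\bg=\bg_1\bg_2\bg_3$ as follows. The factor $\bg_1$ is bounded for $k\ll N$ and moves by $O(1/N)$ at each step. The factor $\bg_3$ is rational, and $\bg_3\Delta$ is a fixed periodic sequence. The factor $\bg_2$ lies in a fixed rational subgroup, and $\xi\circ\bg_2$ is smooth at scale $N$ along no subsequence, for each nontrivial horizontal character $\xi$ of that subgroup. See \cite{GT2} and \cite[Appendix D]{GTZ}.

\smallskip
{\bf (C)} Let $\Lambda_M$ be the von Mangoldt function on the ring of integers $\calO$ of $M$. For affine-linear forms over $\calO$ with pairwise nonproportional linear parts, the average of $\prod\Lambda_M\circ\psi_i$ over a large convex body is asymptotic to the predicted product of local densities. This is Kai's theorem \cite{Kai}.

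\smallskip
{\bf (D)} For nilsequences of degree $\le k$ and each $\varepsilon>0$ there is a $C$ such that every function $\theta$ on a cube in $\Z^r$ satisfies
\[
|\EE_y\,\theta(y)F(\bg(y)\Delta)|\le\varepsilon\,\EE|\theta|+C\|\theta\|_{U^{k+1}}.
\]
This is the easy converse to the inverse theorem, and its usual proof applies to unbounded $\theta$. One approximates $F$ uniformly by a finite sum of functions with vertical frequencies. For each of these one squares the average and applies induction on $k$ to the multiplicative derivatives, which are nilsequences of degree $\le k-1$.

\subsection{Proof of Proposition \ref{primes}}
We may suppose that $r=[M:\Q]\ge2$. Identify $\calO$ with $\Z^r$ by a basis beginning with $1$, and write $\Tr(\calO)=c\Z$. Let $W_0$ be a multiple of $c^2$, divisible enough to give the required approximation.

For $p\notin T$ there is a point of $\Z_p^2$ at which all $L_i$ are units, and all units are norms. With $m=\prod|m_i|$, the Chinese remainder theorem gives a substitution $(s,t)=(s_0,t_0)+mW(s',t')$ which ensures the approximation and for which
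\[
L_i(s,t)/m_i=W\psi_i(s',t')+b_i .
\]
Here $0<b_i<W$, and $b_i$ is the norm of a unit of $\calO/W\calO$. The form $\psi_i$ has linear part $mL_i/m_i$ and bounded constant term. Let $c_i>0$ be the value of this linear part at the given real point.

Fix $i$, and put $W'=W/c$ and $Y=(WN)^{1/r}/W'$. The norm induces a homomorphism $(\calO/W')^*\to(\Z/W)^*$. Let $\calZ$ be a set of representatives, of size $O(W)$, for the fibre over $b_i$. Then $|\calZ|\ge|(\calO/W')^*|/\varphi(W)$. For $z\in\calZ$ consider the integer polynomial
\[
P(y)=P_z(y)=\frac{\Nm(z+W'y)-b_i}{W}.
\]
Its linear part is $\Nm(z)\Tr(y/z)/c$, and its terms of higher degree are divisible by $W/c^2$. So modulo each prime $p\le w$ it is a nonconstant affine-linear function. By Hensel's lemma,
\begin{equation}\label{hensel}
\text{$P$ is equidistributed modulo every integer with no prime factor $>w$.}
\end{equation}
Also $P(y)/N=\Nm(y/Y)+o(1)$ for $y\ll Y$.

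Let $\omega\ge0$ be a smooth bump function on $M\otimes\R$, positive at the scalar $c_i^{1/r}$ and supported near it. The image of $\omega(y)\,dy$ under $\Nm$ has a smooth density $h$, and $h(c_i)>0$. The next lemma is a qualitative form of an argument used for norm forms in \cite{BrM}.

\begin{lemma}\label{nil}
For every nilsequence, and uniformly in $z\in\calZ$,
\[
Y^{-r}\sum_y\omega(y/Y)F(\bg(P(y))\Delta)=N^{-1}\sum_kh(k/N)F(\bg(k)\Delta)+o(1).
\]
\end{lemma}

{\em Proof:} It is enough to prove this along a subsequence of any given sequence, so we may factor $\bg$ as in (B). Cut both sums into small boxes, and into residue classes modulo the period of $\bg_3\Delta$. By (\ref{hensel}) and the definition of $h$, the pair consisting of $k/N$ and the residue class of $k$ has the same limiting distribution on the two sides. It remains to see that $\bg_2\circ P$ is equidistributed, as $\bg_2$ is. By (B), we need only prove the following: if $R$ is a real polynomial of bounded degree and $R\circ P$ is smooth at scale $Y$, then $R$ is smooth at scale $N$.

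We may suppose that $R(0)=0$. Restrict $P$ to the first coordinate axis. There it has degree $r$, leading coefficient $W'^r/W$, and all coefficients of size $W^{O(1)}$. Let $\alpha k^j$ be the top term of $R$. The top coefficient of $R\circ P$ shows that $\alpha$ is within $W^{O(1)}N^{-j}$ of a rational number whose denominator divides a bounded power of $W$. Multiply $R$ by this denominator, remove the top term, and repeat, allowing factors $W^{O(1)}$ in the estimates. We obtain $R=R_1+R_2$, where the coefficients of $R_1$ have denominators dividing $D=W^{O(1)}$, a bounded power of $W$, and the $j$th coefficient of $R_2$ is $O(W^{O(1)}N^{-j})$.

Let $S$ be the polynomial that exhibits the smoothness of $R\circ P$. On a cube of side $Y$, the function $S-R_2\circ P$ takes values in $D^{-1}\Z$, and changes by $O(W^{O(1)}/Y)$ between neighbouring points. So it is constant there. It follows that $R_1\circ P$ is constant modulo $1$, and by (\ref{hensel}) so is $R_1$. It follows also that $R_2\circ P$ has bounded oscillation on the cube. The values of $P$ on the cube are $O(N/Y)$-dense in an interval of length $\asymp N$, so $R_2$ has bounded oscillation on that interval. Hence its $j$th coefficient is $O(N^{-j})$. $\Box$

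\smallskip
Put $\varrho=\operatorname{Res}_{s=1}\zeta_M(s)\cdot|(\calO/W')^*|/W'^r$. Let $\theta_z(y)=\varrho\log\Nm(z+W'y)$ if this norm is a prime number, and $\theta_z(y)=0$ otherwise. On a cube near $Yc_i^{1/r}$ of side $\asymp Y$, this differs from $\varrho\Lambda_M(z+W'y)$ only on a set of density $O(Y^{-1/2})$. Expand a Gowers norm of $\theta_z-1$ on such a cube and apply (C) to each term, with $W$ held fixed. The local densities at $p\le w$ are cancelled by $\varrho$, and the others are $1+O(p^{-2})$. So all these norms are $o(1)$, uniformly in $z$, if $w$ grows slowly enough.

Define
\[
\Phi_i(k)=NY^{-r}\,\EE_{z\in\calZ}\sum_{y\colon P_z(y)=k}\omega(y/Y)\theta_z(y),\qquad h_i(k)=h(k/N).
\]
A prime number is the norm of only $O(1)$ of the elements $z+W'y$ that occur. Indeed, there are at most $r$ ideals of that norm, and two of these elements generating the same ideal differ by a unit with bounded conjugates. Hence $\Phi_i\ll(\varphi(W)/W)\log N$.

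The composite of a nilsequence with $P$ is a nilsequence on $\Z^r$. By (D), applied on small cubes where $\omega$ is nearly constant, we may replace $\theta_z$ by $1$ in the correlation of $\Phi_i$ with a nilsequence. By Lemma \ref{nil}, $\Phi_i-h_i$ then has correlation $o(1)$ with every nilsequence.

Now (A) gives $\sum\prod_i\Phi_i(\psi_i(s',t'))\gg N^2$, the sum being over $N$ times a small box about the given real point. The $O(N)$ pairs for which two of the $L_i/m_i$ coincide contribute $o(N^2)$. For any other pair that contributes, the $L_i/m_i$ are distinct large primes and are norms from $\calO$. Since $M$ is Galois, they split completely in $M$. $\Box$

\section{Proof of the main theorem}

Fix $d_*$, $T_0$, $\Sigma$ and $M$ as in Proposition \ref{model}.

\begin{proposition}\label{twist}
There is a $d$ satisfying the hypotheses of Proposition \ref{model}(c) such that
\[
\Sel^{(2)}(J_d)=\Sigma\oplus\Pi,
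\]
where $\Pi$ lies in the image of $J_d(\Q)$ and has dimension $2g$ or $2g+1$.
\end{proposition}

{\em Proof:} Suppose first that $\dim\Sel^{(2)}(J_{d_*})$ is odd. Apply Proposition \ref{shrink} to $\dd=(d_*)_{v\in T_0}$ and $F=\Q(\Sigma,\sqrt{-1})$. By (a) and (b) we get an enlargement $\dd'$, by a set of primes $Q$, whose Selmer group contains $\Sigma$ with codimension at most $1$. We arrange that the Frobenius elements of $Q$ have product $1$ in $M$. Then $\prod_{q\in Q}q$ is a square at each place of $T_0$. Choose a prime $p$ that splits in $M$ such that $d=d_*p\prod q$ has the square classes prescribed by $\dd'$ at $Q$. This is possible because $M$ is unramified at $Q$. By Lemma \ref{complete} and Fact 4, we have $\Sel^{(2)}(J_d)=\Sigma\oplus\kappa_d(V)$.

Suppose from now on that $\dim\Sel^{(2)}(J_{d_*})$ is even. Let $L_0,\dots,L_n$ be as in Fact 3.

\smallskip
{\bf The local points.} Let $D>0$ be an integer whose prime factors are the primes of $T_0$, such that every $v$-adic integer congruent to $1$ modulo $D$ is a square and a norm from $M\otimes\Q_v$, for each finite $v\in T_0$. For each $\theta\in\Gamma$ choose $\sigma\in G_{\Q(\Sigma,\sqrt{-1})}$ with $\gamma(\sigma)=\theta$. For each $\theta$ and each $i\ge1$, choose two new primes with Frobenius $\sigma$ and $\sigma^{-1}$ in $M(\mu_D)$. Let $m_i$ be the product of the primes chosen for $i$; then $m_i\equiv1\pmod D$. Choose a further prime $\ell$ which splits in $M$, and modulo which all these primes are squares. Put $m_0=d_*\ell D^2$. Let $T_1$ consist of $T_0$, $\ell$ and the primes dividing the $m_i$. Then $\ell$ is a square at every other place of $T_1$.

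With $c$ a nonresidue modulo $\ell$, set
\[
(s_v,t_v)=\begin{cases}(1,m_0)&\text{if $v\in T_0$ is finite,}\\
(a_i+v,1)&\text{if $v\mid m_i$ and $i\ge1$,}\\
(c,c\ell)&\text{if $v=\ell$.}\end{cases}
\]
At the real place take $(1,\varepsilon d_*)$ with $\varepsilon>0$ small. The product $\prod L_i(s_v,t_v)$ has the square class of $d_*$ at $v\in T_0$, and that of $\ell$ at $v=\ell$.

Proposition \ref{primes} gives a pair of integers close to these points, at which the forms take values $L_i^0=m_ip_i^0$, with distinct primes $p_i^0$ that split in $M$. Put $d^0=\prod_{i=0}^nL_i^0$ and $\kappa^0=\sum_{i=1}^n[L_i^0]w_i$. Let $\dd$ be the partial twist given by $d^0$ on $T_1\cup\{p_1^0,\dots,p_n^0\}$. Its Selmer group contains $\Sigma$, and by Fact 3 it contains $\kappa^0$.

\smallskip
{\bf Shrinking.} Let
\[
F=\Q\Bigl(\Sigma,\sqrt{-1},\sqrt\ell,\sqrt{L_1^0},\dots,\sqrt{L_n^0}\Bigr).
\]
We can move any element of $G_{\Q(\Sigma,\sqrt{-1})}$ into $G_F$ by inertia at $\ell$ and the $p_i^0$. Hence $\gamma(G_F)=\Gamma$. We claim that $\Sel_F(\dd)=\Sigma\oplus\langle\kappa^0\rangle$.

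An element of $\Sel_F(\dd)$ has the form $b+[\ell]x+\sum_{i=1}^n[L_i^0]x_i$, where $b$ vanishes on $G_{\Q(\Sigma,J[4])}$. The terms other than $b$ are trivial at $T_0$. So $b\in\Sigma$ by (b), and we may suppose that $b=0$. The condition at $\ell$ says that $\sum x_i=0$. Thus $x_i=\phi(w_i)$ for some $\phi\in\End(V)$, and our class is $[\ell]x+\phi\circ\kappa^0$.

At a prime $q$ chosen for $i$ and $\theta$ we have $\kappa^0(\tau_q)=w_i$, and therefore $\kappa^0(\varphi_q)=\theta w_i$. The condition at $q$ is then $\phi\theta w_i=\theta\phi w_i$. By (I), $\phi$ is a scalar, so we may suppose that $\phi=0$. Finally $p_1^0$ is a nonresidue modulo $\ell$, so the condition at $p_1^0$ gives $x=0$. This proves the claim.

Proposition \ref{shrink} now gives an enlargement $\dd'$ of $\dd$, by a set $Q$ of primes that split in $F$, with
\begin{equation}\label{bound}
\dim\Sel(\dd')\le\dim\Sigma+2.
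\end{equation}
As before, we make the Frobenius elements of $Q$ have product $1$ in $M$, so that $\prod_{q\in Q}q$ is a square at each place of $T_0$.

\smallskip
{\bf Restoring the point.} Replace $m_0$ by $m_0\prod_{q\in Q}q$, both as a multiplier and in the local points at $T_0$. Keep the other local points, and take $(s_q,t_q)=(1,d_q)$ for $q\in Q$. Apply Proposition \ref{primes} again, with the set $T_1\cup Q$. We get $(s,t)$ with $L_i(s,t)=m_ip_i$, where the $p_i$ split in $M$. Put $d=\prod_{i=0}^nL_i(s,t)$. This twist satisfies the hypotheses of Proposition \ref{model}(c). Let $\dd''$ be the partial twist given by $d$ on $T_1\cup Q\cup\{p_1,\dots,p_n\}$. We show that $\Sel(\dd'')\cong\Sel(\dd')$.

The two partial twists agree up to squares on $T_1\cup Q$. For $i\ge1$, the quotient $p_i/p_i^0=L_i(s,t)/L_i^0$ is a square at every place of $T_1\cup Q$; at $Q$ this holds because $\sqrt{L_i^0}\in F$. So $p_i$ and $p_i^0$ have the same Frobenius in $E_{T_1\cup Q}$. The two Selmer groups are therefore described by the equations (\ref{old}) and (\ref{new}) over $T_1\cup Q$, with the same $\sigma_i$. Only the matrices $\Lambda$ may differ.

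Let $\beta_i=[t](\varphi_{p_i})$ for $i\ge1$. For $j\ne0,i$ we have $L_j\equiv(a_i-a_j)t\pmod{p_i}$, and $a_i-a_j$ is a square modulo $p_i$. So $[L_j](\varphi_{p_i})=\beta_i$ for all $j\ne i$. The same is true for $j=i$, since $[d](\varphi_{p_i})=0$ and $n$ is odd. Hence
\[
\Lambda_{ij}=\beta_i+[m_j](\sigma_i)\qquad(1\le i,j\le n).
\]
The same computation applies to the $p_i^0$. The symmetry of $\Lambda$ determines the differences $\beta_i-\beta_j$. So the two matrices are either equal or differ in every entry, and the equations (\ref{new}) differ at most by the term $\sum_ix_i$.

But this term vanishes on every solution of (\ref{old}). Indeed, $-1$ and all the other primes of $T_1\cup Q$ are squares modulo $\ell$, and $[\ell](\varphi_\ell)=0$. So $\gamma(\varphi_\ell)=0$, and $b(\varphi_\ell)=0$ for every $b$ unramified outside $T_1\cup Q$. Each $p_i$ with $i\ge1$ is a nonresidue modulo $\ell$. The condition at $\ell$ is therefore $\sum_ix_i=0$. Thus the two systems have the same solutions.

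Let $\Pi$ be spanned by $\kappa_d(V)$ and the class $\sum_{i\ge1}[L_i(s,t)]w_i$ of Fact 3. Looking at inertia at $p_0$ and $p_1$, we see that $\dim\Pi=2g+1$ and $\Pi\cap\Sigma=0$. By (\ref{bound}) and Lemma \ref{complete}, applied with $p=p_0$, the subspace $\Sigma\oplus\Pi$ has codimension at most $1$ in $\Sel^{(2)}(J_d)$. Its dimension is even, so by Fact 4 it is the whole group. $\Box$

\smallskip
{\em Proof of Theorem \ref{main}:} Take $d$ and $\Pi$ as in Proposition \ref{twist}. Classes of rational points pair trivially with everything. So by Proposition \ref{model}(c), the radical of $\langle\ ,\ \rangle_d$ is $\Pi\oplus\langle\delta\rangle$. Let $H\subset\Sel^{(2)}(J_d)$ be the preimage of the maximal divisible subgroup of $\Sha(J_d)$. Then
\[
\Pi\subset H\subset\Pi\oplus\langle\delta\rangle.
\]
The quotient of $\Sha(J_d)[2^\infty]$ by its divisible subgroup is finite and carries a nondegenerate alternating pairing. Its $2$-torsion, which is $\Sel^{(2)}(J_d)/H$, thus has even dimension. Since $\dim\Sigma$ is odd, $H\ne\Pi$. Hence $\delta\in H$, and the $2^\infty$-Selmer rank is $\dim H-2g\in\{1,2\}$.

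If $\Sha(J_d)[2^\infty]$ is finite, then $Y_d\cong J_d$ and $J_d(\Q)$ is infinite. By (I), $V$ has no proper nonzero $\Gamma$-stable subspace, so $J_d$ is simple over $\Q$. Therefore $Y_d(\Q)$ is Zariski dense in $Y_d$, and $X(\Q)$ is Zariski dense in $X$. $\Box$

\section{Connections with intersections of three quadrics}

For a split sextic, the K3 surfaces $V_\delta$ of \cite{LvL} and \cite{Corn} are diagonal, and the theorem takes the following form.

\begin{corollary}
Let $u(x)=\prod_{i=0}^5(x-r_i)$ with distinct $r_i\in\Q$, and let $\delta_0,\dots,\delta_5\in\Q^*$ have square product. Suppose that the fifteen differences $r_i-r_j$, $i<j$, are independent in the quotient of $\Q^*/\Q^{*2}$ by $-1$ and the $\delta_i/\delta_j$. Assume that the Jacobians of the quadratic twists of $y^2=u(x)$ have finite $\Sha[2^\infty]$. Then the algebraic Brauer-Manin obstruction is the only obstruction to the Hasse principle on the surface
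\[
\sum_{i=0}^5\frac{\delta_i}{u'(r_i)}x_i^2=\sum_{i=0}^5\frac{\delta_ir_i}{u'(r_i)}x_i^2=\sum_{i=0}^5\frac{\delta_ir_i^2}{u'(r_i)}x_i^2=0
\]
in $\PP^5$.
\end{corollary}

{\em Proof:} The equations say that the polynomial of degree $\le5$ with values $\delta_ix_i^2$ at the $r_i$ has degree $\le2$. So this is the Kummer surface of a class $\delta$ with $\Q(\delta)=\Q(\sqrt{\delta_i/\delta_j})$; see \cite[\S3]{Corn}. Send $r_0$ to infinity, so that the $a_i$ are the numbers $1/(r_i-r_0)$ times a common square. For $i\ne j$ we have $e(\gamma(\sigma)w_i,w_j)=[a_i-a_j](\sigma)$. By hypothesis these ten characters are independent on $G_{\Q(\delta,\sqrt{-1})}$. So $\Gamma$ is the ten-dimensional space of all self-adjoint operators, which generates $\End(V)$. $\Box$

\begin{remark}
The even case cannot be avoided by choosing a different adelic point. Suppose that the characters $e(\delta,w)$, $w\in V$, span $\Q_v^*/\Q_v^{*2}$. If $\delta$ lies in both $\calK_v(d)$ and $\calK_v(d')$, it is orthogonal to every $\kappa_d(w)-\kappa_{d'}(w)=[dd']w$. So $d/d'$ is a square at $v$. When this happens at all bad places, Fact 4 shows that all $d$ for which $Y_d$ is locally soluble give the same parity.

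For an example, take $f=x(x-1)(x-2)(x-3)(x-5)$, whose bad primes are $2$, $3$ and $5$. The operators $\gamma(\sigma)$, $\sigma\in G_{\Q(\sqrt{-1})}$, generate $\End(V)$: the one coming from inertia at $5$ has rank one, and its image is a cyclic subspace. Let $x=s/t$ lie between $0$ and $1$, be $2$-adically close to $8$, be $3$-adically close to $4$, and be $5$-adically close to $10$ or to $15$. Choose it so that each $L_i$ has odd valuation at a good prime of its own. The class $\delta=\sum[L_i]w_i$ then satisfies (I). Its characters span the same space as the ratios $(x-a_i)/(x-a_j)$, and these give all square classes at $\infty$, $2$, $3$ and $5$.

At the bad places, the two choices of $x$ give twists that differ only at $5$, and there by the unramified class. The component group at $5$ has order $2$, so the local norm map has a cokernel of order $2$, and the two parities are opposite. One of the choices therefore forces even parity. So does every class with the same restrictions at the bad places, such as $\delta+b_1$ with $b_1$ as in the proof of Proposition \ref{model}.
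\end{remark}

\end{document}
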